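# A nearly integrable Hamiltonian with an orbit dense in an energy surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Herman asked whether a smooth Hamiltonian close to |p|²/2 can have an orbit dense in an energy surface. We show that it can, in every number n ≥ 6 of degrees of freedom, with a perturbation arbitrarily small in the C^∞ topology.

## 1. Introduction

Let 𝕋 = ℝ/ℤ and H₀(q,p) = |p|²/2 on 𝕋ⁿ×ℝⁿ. By KAM theory, small smooth perturbations of H₀ are not ergodic on energy surfaces, and for n = 2 they have no dense orbit there. In connection with the quasi-ergodic hypothesis, Herman [He] asked for one example of a C^∞ Hamiltonian, in a small C^k neighbourhood of H₀, with a dense orbit on the unit energy surface.

**Theorem.** *Let n ≥ 6, k ∈ ℕ and ε > 0. There is a C^∞ Hamiltonian H on 𝕋ⁿ×ℝⁿ, equal to H₀ outside a compact set, with ‖H−H₀‖_{C^k} < ε, whose flow has a forward orbit dense in H⁻¹(1/2).*

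By scaling, 1/2 may be replaced by any positive energy. For large k and small ε, KAM tori fill most of the measure of this surface, so the flow is transitive but not ergodic. The surface is also fibrewise strongly convex. Hence the standard flat metric on 𝕋ⁿ, n ≥ 6, is a C^∞ limit of Finsler metrics, not necessarily reversible, with transitive geodesic flow.

Our proof does not cover n = 3, 4, 5, and we make no genericity claim.

### Previous results

For n = 3, Kaloshin and Saprykina [KS] constructed a perturbation with an orbit whose closure has maximal Hausdorff dimension. Kaloshin, Zhang and Zheng [KZZ] obtained an orbit closure of positive measure. Guardia and Kaloshin [GK] obtained an orbit closure of almost full measure, for a class of perturbations of any convex integrable system with two and a half degrees of freedom. In these last two works the measure comes from the KAM tori on which the orbit accumulates. They do not give density in the gaps between the tori. Generic diffusion theorems such as [KZ] give orbits visiting finitely many open sets prescribed in advance.

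Transitivity on whole energy surfaces is known for generic Hamiltonians of class C² only [BFRV], and for perturbations of degenerate integrable systems [Ka]. Large robustly transitive sets near direct products are constructed in [NP] and [Pa]. To our knowledge, Herman's question was open for every n ≥ 3.

### Method

We take from [GK] the idea of an infinite connected system of resonant channels, made hyperbolic by smaller and smaller perturbations. Our channels are *open sets* with dense union, and we control every orbit in them.

Section 2 shows that a dense connected channel, called a *tube*, can be made transitive. It uses Brin's argument [Br] and perturbations of stable–unstable quadrilaterals, as in [DW]. Section 3 creates a dense family of periodic spots in two degrees of freedom. Section 4 threads one tube through the product of three such systems. Two factors supply hyperbolicity while the tube crosses the invariant tori of the third. This is why n ≥ 6.

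Single periodic spots were created in [BCI]. The idea of inserting a hyperbolic geodesic flow in a periodic region comes from [BI]. Partial hyperbolicity on an open dense set, with rates tending to zero, appears in [HPT].

### Tools

Besides standard symplectic normal form theorems, we use three results.

**(F1)** [Gi] Every closed nonorientable surface whose Euler characteristic is negative and divisible by 4 has a Lagrangian embedding in ℂ².

**(F2)** [Sc] For a continuous linear cocycle Aᵗ over a flow on a compact metric space, lim t⁻¹ log max‖Aᵗ‖ is the supremum of the top Lyapunov exponents of the ergodic measures.

**(F3)** [HPS] A compact invariant set of a flow is *partially hyperbolic* if it has a dominated splitting E^s⊕E^c⊕E^u with E^s uniformly contracted and E^u uniformly expanded. This property persists for C¹-close flows that leave the set invariant. The bundles E^s and E^u are tangent to unique strong stable and unstable leaves. The bundles, and compact pieces of the leaves, depend continuously on the point and on the flow.

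By domination, E^s at a point is determined by the derivative along its forward orbit, and E^u by the derivative along its backward orbit. Strong leaves of a Hamiltonian flow lie in energy levels.

## 2. Tubes and transitivity

Fix a connected surface Σ as in (F1), with a metric of curvature −1. Let M be its unit cotangent bundle. Write T\*Σ∖0 = M×(0,∞), where the second coordinate r is the norm. The Hamiltonian field X_r generates the geodesic flow gᵗ on M.

Let H be a proper smooth Hamiltonian on 𝕋ⁿ×ℝⁿ, with flow φᵗ and regular level S = H⁻¹(1/2). A **tube** for H is a relatively compact invariant open set Ω with a smooth map

Π = (π,r): Ω → M×(0,∞)

satisfying the following four conditions.

**(T1)** Π preserves Poisson brackets, and dΠ(X_H) = λX_r for a function λ > 0.

The Hamiltonian fields of functions of Π then span an integrable distribution, on which dΠ is an isomorphism. The *horizontal lift* of a path in M is its lift tangent to this distribution with r constant.

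**(T2)** There is a continuous u: Ω → (0,∞), constant along orbits and horizontal paths, such that each *block* {u ≥ c}, c > 0, is compact.

**(T3)** Vectors in E^c := (dπ)⁻¹(ℝX_r) grow subexponentially under Dφᵗ as t → ±∞.

**(T4)** Each fibre π⁻¹(m)∩S is connected.

**Proposition 1.** *Suppose H has a tube with Ω∩S dense in S. Then there are arbitrarily C^∞-small compactly supported P such that H+P has a forward orbit dense in {H+P = 1/2}.*

Darboux coordinates on T\*Σ pull back under Π and can be completed to Darboux coordinates on Ω. Thus Ω is locally a symplectic product T\*Σ×Y, and (T1) says that H depends only on r and y ∈ Y.

It follows that H is constant on horizontal paths, and that the horizontal lifts E^s, E^u of the two horocyclic directions are invariant. They are contracted and expanded at rate λ. By (T3) and (F2), every block is partially hyperbolic.

By (T2), every path in M can be lifted in full. The resulting holonomy between fibres of π depends only on the homotopy class of the path. Let Rᵗ be the horizontal lift of gᵗ.

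### 2.1 Quadrilaterals

**Lemma 2.** *The flow gᵗ has a periodic orbit γ and distinct orbits γ₀, γ₁, … homoclinic to γ such that:*

1. *each set Γ_i = γ ∪ γ₀ ∪ ⋃_{j≥i} γ_j, i ≥ 1, is compact;*
2. *for each j ≥ 1 there is a path L_j of four horocyclic arcs (stable, unstable, stable, unstable) whose successive vertices lie on γ, γ₀, γ_j, γ₀, γ;*
3. *L_j is homotopic with fixed ends to a segment of γ of signed length s_j, where s_j ≠ 0 and s_j → 0.*

*Proof.* In the upper half-plane, write (a,b) for the geodesic from a to b. We may assume that T(x) = e^ℓx, ℓ > 0, is a deck transformation. Choose another one, T′, with T′{0,∞} disjoint from {0,∞}. Put ξ = T′⁻¹(0) and η_j = TʲT′(∞).

Let γ, γ₀ and γ_j be the projections of (0,∞), (0,T′∞) and (ξ,η_j), for j large. Both (ξ,∞) and (0,η_j) project to γ₀.

The geodesic (ξ,η_j) follows (ξ,∞) up to height |η_j|^{1/2}, and follows (0,η_j) afterwards, with errors tending to zero. So the γ_j accumulate only on γ∪γ₀.

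Take a small cross-section that γ₀ meets once and γ misses. For large j the orbit γ_j meets it at least twice, so it differs from γ and γ₀. After passing to a subsequence the γ_j are distinct, and (1) holds.

Let L_j be the projection of a horocyclic path with vertices on

(0,∞), (ξ,∞), (ξ,η_j), (0,η_j), (0,∞).

Its displacement along (0,∞) is given by the usual cross-ratio formula, s_j = ±2 log(1−ξ/η_j). Choose b with |ξ| < b < |η_j|. The path stays in the contractible set of vectors whose geodesic runs from {|x|<b} to {|x|>b}∪{∞}. This gives (3). ∎

### 2.2 Admissible perturbations

All perturbations below are so small that 1/2 remains a regular value. Fix a small ϑ > 0, specified in Lemma 3. Call P ∈ C_c^∞(Ω) **admissible** if:

- π(supp P) misses Γ_i for some i;
- for some c with supp P ⊂ {u>c}, the block {u≥c} is partially hyperbolic for H+P, and dπ maps its one-dimensional strong bundles to lines at angle less than ϑ from the corresponding horocyclic directions.

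The function 0 is admissible. Orbits in {u≤c} are unperturbed, so the second condition holds on every larger block as well. Strong leaves through points of {u≤c} are the unperturbed ones and lie in levels of u. Hence no strong leaf crosses {u=c}, and H+P has continuous strong foliations on all of Ω. An *su-path* is a finite concatenation of arcs in their leaves.

**Lemma 3.** *If ϑ is small enough, the following hold for every admissible P.*

*(a) Every point of Ω is joined to π⁻¹(γ) by an su-path of H+P.*

*(b) Let x, y be the ends of a horizontal lift of a stable horocyclic arc. Suppose their forward φ-orbits miss supp P and project to curves converging to γ. Then x and y lie on one strong stable leaf of H+P. The same holds for unstable arcs and backward orbits.*

*(c) Let O be an open subset of Ω∩{H+P=1/2}, invariant under the flow of H+P. Its closure in Ω is a union of strong stable leaves and a union of strong unstable leaves.*

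*Proof.* (a) Starting at m ∈ M, move a distance a along the unstable horocycle, then a distance b along the stable one. This surface, parametrized by (a,b), is transverse to the geodesic flow. It meets γ, because the unstable horocycle meets the weak stable manifold of γ.

A transverse intersection persists under C⁰-small changes of the surface. By compactness of M, the range of (a,b) and the allowed error can be chosen independently of m.

Now perform the same construction with the strong leaves of H+P, parametrized by the arclength of their projections. By Gronwall's inequality, the projected surface is within the allowed error if ϑ is small.

(b) Let σ be the lifted arc. For large t, the arc φᵗσ and all its later images project close to γ, so they miss supp P. Along φᵗσ the perturbed and unperturbed bundles E^s therefore agree, and φᵗσ lies in a perturbed strong leaf. The perturbed flow for time −t takes its ends to x and y.

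(c) Let x ∈ O be forward recurrent and let y lie on its strong stable leaf. The orbit of y accumulates at x, so y ∈ O. Recurrent points are dense by Poincaré recurrence, and continuity of the leaves gives the claim. Reverse time for unstable leaves. ∎

### 2.3 Connecting two open sets

**Lemma 4.** *Let P be admissible, and let U, V ⊂ Ω be open sets meeting {H+P=1/2}. There are admissible P′ arbitrarily C^∞-close to P such that some orbit of H+P′ of energy 1/2 meets both U and V.*

*Proof.* Choose i with π(supp P)∩Γ_i = ∅, and put Λ = S∩π⁻¹(γ). By Lemma 3(a), there are x, y ∈ Λ joined by su-paths to U and V respectively.

Let m ∈ γ_i be the middle vertex of L_i, and let F = S∩π⁻¹(m). Holonomy from m along the two halves of L_i gives maps χ₋, χ₊: F → Λ. Each is a bijection onto a fibre, and

χ₊ = R^{s_i}∘χ₋. (1)

Choose w₀, w₁ ∈ F such that the R-orbits of χ₋(w₀) and χ₋(w₁) contain x and y respectively. By (T4), an embedded arc σ ⊂ F joins w₀ to w₁. If w₀ = w₁, let σ be that point.

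*The perturbation.* Take a small disc 𝒯 ⊂ M through m, transverse to the geodesic flow. Choose it to meet γ_i only at m, with closure disjoint from Γ_{i+1} and from π(supp P). Then 𝒮 = S∩π⁻¹(𝒯) is a symplectic cross-section in S.

Choose b ∈ C_c^∞(𝒮) whose Hamiltonian flow runs along σ from w₀ to w₁ in time one. To do so, prescribe b = 0 and X_b = σ′ along σ. These conditions are compatible because ω(σ′,σ′) = 0.

By the neighbourhood theorem for hypersurfaces, a neighbourhood of σ∪supp b has symplectic product coordinates (t,E,w), with w ∈ 𝒮 and |t| < 2t₀, in which S = {E=0} and (t,0,w) = φᵗw. Thus H−1/2 = μE with μ nowhere zero. We take this neighbourhood so thin that its projection misses Γ_{i+1} and π(supp P).

Let α(t) be a bump function supported in (−t₀,t₀), with integral one. Let β(E) be a cutoff equal to one near zero. Set

P′ = P + N⁻¹ μ α(t) β(E) b(w).

For large N, (F3) shows that P′ is admissible, and that x and y are still joined to U and V by su-paths of H+P′.

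In these coordinates the new energy surface is E = −α(t)b(w)/N. Write w^± = φ^{±t₀}w. The characteristics of the new surface take w⁻ to ψ(w)⁺, where ψ is the time-1/N map of b.

*The connection.* Let O be the union of the orbits of H+P′ of energy 1/2 that meet U. Let 𝒜 be its closure in Ω. By Lemma 3(c), x ∈ 𝒜.

For j > i, Lemma 3(b) applies to every leg of every lift of every translate gᵗL_j. So 𝒜∩Λ is invariant under R^{±s_j}. It is closed and 0 ≠ s_j → 0, so it is invariant under the whole flow R.

Let w ∈ σ. Its φ-orbit meets 𝒮 only at w. Hence the backward orbit of w⁻ and the forward orbit of w⁺ miss supp P′.

Lift L_i so that its middle vertex is w. The first half of the lift ends with an unstable leg. Apply φ^{−t₀} to this half and use Lemma 3(b),(c). Since the flow on Λ is unperturbed, we get

w⁻ ∈ 𝒜 ⇔ χ₋(w) ∈ 𝒜.

The second half begins with a stable leg, and similarly gives w⁺ ∈ 𝒜 ⇔ χ₊(w) ∈ 𝒜. By (1), all four conditions are equivalent.

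The points ψʲ(w₀), 0 ≤ j ≤ N, lie on σ, and w⁻ and ψ(w)⁺ lie on one perturbed orbit. Starting from χ₋(w₀) ∈ 𝒜, we obtain χ₋(w₁) ∈ 𝒜 after N steps. Therefore y ∈ 𝒜. So 𝒜 meets V, and hence O meets V. ∎

*Proof of Proposition 1.* List all pairs from a countable base of Ω, each infinitely often. Start with P = 0 and go through the list, applying Lemma 4 whenever both sets meet the current energy surface.

An orbit segment joining two open sets on a regular level persists under C²-small perturbations. We can therefore choose the increments so small that they sum in C^∞ to an arbitrarily small P, and every connection made survives in the limit.

Let S′ = {H+P=1/2}. An open set meeting S′ meets the energy surfaces of all late stages. So any two nonempty open subsets of Ω∩S′ are joined by an orbit.

The set Ω∩S′ is dense in S′. Indeed, P = 0 off Ω, so an open subset of S′ missing Ω lies in S. Both are hypersurfaces, so it is open in S, and hence empty.

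Thus the flow on S′ is topologically transitive. By recurrence, connections can be made in positive time. Baire's theorem gives a dense forward orbit. ∎

## 3. Dense periodic spots in two degrees of freedom

A **spot** of a Hamiltonian h on 𝕋²×ℝ² is an open set with symplectic coordinates

(θ,J,z) ∈ 𝕋 × (open interval) × D, where D ⊂ ℂ is an open disc centred at 0,

in which h depends only on J, with nonzero derivative. Spots are invariant.

**Proposition 5.** *There are smooth h arbitrarily C^∞-close to |p|²/2, and equal to it for |p| ≥ 2, such that:*

*(a) h(q,0) = 0 and p·∂_p h ≥ |p|²/2, so every positive level is regular and connected;*

*(b) for each δ > 0, the flow of h satisfies ‖Dφᵗ‖ ≤ C_δ e^{δ|t|};*

*(c) there is a countable family of disjoint spots whose union is dense in {0<h<1/2}, and h takes each value in (0,1/2) on one of them.*

Call an orbit *good* if it lies in a spot, or if its closure is a torus of an action-angle chart in which h depends only on the actions. This property depends only on h near the orbit closure.

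Good orbits are dense in any such chart on which dh ≠ 0. Indeed, on any ball of actions the frequency direction either takes an irrational value, or is constant and rational. In the second case h locally depends on one action, after an integral linear change of coordinates, and every orbit there lies in a spot.

Call h **tame** if good orbits are dense and all Lyapunov exponents of all ergodic measures vanish.

**Lemma 6.** *Let h be tame. Suppose that in action-angle coordinates (q,p,θ,J) we have ∂_J h ≠ 0, and the levels h = E are the graphs J = −K(p,E). Suppose K(·,E) has a nondegenerate critical point p₀(E), depending smoothly on E near a compact interval ℰ, which may be a point.*

*Then an arbitrarily C^∞-small perturbation, supported arbitrarily near the tori {p=p₀(E), E∈ℰ}, gives a tame Hamiltonian with a spot whose energies include ℰ. The spot can be placed arbitrarily near the orbits {q=0, p=p₀(E), E∈ℰ}.*

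*Proof.* Take a small closed box ℛ = {|p−p₀(E)| ≤ d, E ∈ ℰ′} on which K_pp ≠ 0, with ℰ ⊂ int ℰ′. By the Morse lemma,

K = K₀(E) + σ p̄(p,E)²/2, with σ = ±1 and ∂_p p̄ > 0.

Choose a smooth function w on 𝕋 that equals q² near 0, is constant on an interval around 1/2, and has no other critical points. Thus w″ ≥ 0 wherever w′ = 0.

Let χ = χ₁(E)χ₂(p−p₀(E)) be a nonnegative cutoff supported in int ℛ, with χ₁ = 1 near ℰ and χ₂ = 1 near 0. For ν = 2π/N, with N a large integer, put

K̃ = K + σν²χ w(q) / (2(∂_p p̄)²).

Define h̃ implicitly by J = −K̃(q,p,h̃). Then h̃−h is supported in the interior of 𝕋²×ℛ and tends to zero in C^∞ as N → ∞. With θ as time, the motion on the level E is that of the one-degree-of-freedom Hamiltonian K̃(·,·,E).

*Tameness.* For small ν we have σK̃_pp > 0, and the critical points of K̃(·,·,E) lie where χ₂ = 1. At a critical point, either χ₁(E) = 0 or w′(q) = 0. In both cases K̃_qp = 0 and σK̃_qq ≥ 0. So no equilibrium is hyperbolic.

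All other recurrent orbits of this system on the annulus are periodic. Hence all its exponents vanish. The flow and energy directions of h̃ also have zero exponents.

On 𝕋²×ℛ the integrals h̃ and J are independent on an open dense set. By Sard's theorem, their regular common levels are dense. The components of these levels are compact, because the boundary of 𝕋²×ℛ consists of unperturbed tori. By the Arnold–Liouville theorem, good orbits are dense in 𝕋²×ℛ. Good orbits outside this invariant set remain good. So h̃ is tame.

*The spot.* For fixed E, the coordinates q̄ = q/∂_p p̄ and p̄ are symplectic. Near their origin, and for E near ℰ,

K̃ = K₀(E) + σ(p̄² + ν²q̄²)/2.

So the return map to {θ=0} is linear of order N. Choose a small disc D near the origin of the (q̄,p̄)-plane, disjoint from its N−1 other iterates.

Flow from the points of the section with coordinates (E,z), z ∈ D, for time t. The symplectic form pulls back to ω_D + dE∧(dt+α_E), where α_E is a one-form on D. Closedness gives α_E = d_z f for a smooth f(E,z). With t′ = t+f, the form is ω_D + dE∧dt′.

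Translation of t′ by the period T(E,z) preserves this form, so T depends only on E. The angle t′/T(E), the action ∫T dE and the recentred coordinate z define a spot. ∎

*Proof of Proposition 5.* Every perturbation will be supported in {0<|p|<2}, and so small that p·∂_p h > |p|²/2 remains true for p ≠ 0.

First apply Lemma 6 to |p|²/2 with ℰ = [2^{−j−1}, 2^{−j}], for every j ≥ 1. Use the resonant tori along the p₁-axis for odd j and along the p₂-axis for even j. Choose disjoint boxes, and perturbations summable in C^∞. Their sum is flat at p = 0. The result is tame, and its spots carry all energies in (0,1/2).

Next go through a countable base of {0<|p|<2}. If the current open set U meets a spot already selected, do nothing. Otherwise U misses the closure Z of the union of the selected spots, which is invariant. Take a good orbit meeting U.

If this orbit lies in a spot, shrink the spot around it so that it misses Z, and select it.

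Otherwise its closure is a minimal torus, which must miss Z. Shrink its action-angle chart so that every torus misses Z and meets U. Perturb h as a function of the actions so that a level curve has nonzero curvature somewhere. At some nearby point the curvature is nonzero and the normal direction is rational. After an integral linear change of coordinates and a translation of q, Lemma 6 gives a spot meeting U and missing Z. Select it.

Later perturbations do not affect selected spots. The Hamiltonian at stage i is tame. By (F2), there is T_i > 0 with ‖Dφ^{±T_i}‖ < e^{T_i/i} on {|p|≤2}. Choose all later perturbations small enough to preserve these inequalities and to converge in C^∞. The limit satisfies (a), (b) and (c). ∎

From now on, "spot" means a member of the family in (c).

## 4. A dense tube

Write points of 𝕋ⁿ×ℝⁿ as (x₁,x₂,x₃,q′,p′), with x_j ∈ 𝕋²×ℝ² and (q′,p′) ∈ 𝕋^{n−6}×ℝ^{n−6}. Put

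H₁ = h(x₁)+h(x₂)+h(x₃)+|p′|²/2, S₁ = H₁⁻¹(1/2).

**Proposition 7.** *There are arbitrarily C^∞-small compactly supported G such that H₂ = H₁−G has a tube whose intersection with S₂ = H₂⁻¹(1/2) is dense in S₂.*

### 4.1 Cells

The map τ = (h(x₁),h(x₂),p′) is a first integral of H₁. Let 𝒫 ⊂ ℝ^{n−4} be the open convex set of τ = (E₁,E₂,p′) for which

E₁, E₂ and E₃ := 1/2 − E₁ − E₂ − |p′|²/2

are positive. Note that dim 𝒫 ≥ 2.

A **cell** C consists of three spots B₁, B₂, B₃ and a component 𝒫_C of {τ ∈ 𝒫 : E_j ∈ h(B_j) for all j}. We identify it with the open subset {x_j ∈ B_j, τ ∈ 𝒫_C} of S₁. The cells are disjoint. Their union is dense in S₁, because each projection S₁ → 𝕋²×ℝ² is a submersion where τ ∈ 𝒫.

Where x_j ∈ B_j for all j, we have symplectic coordinates (θ,I,z). Here θ ∈ 𝕋^{n−3}, I = (J₁,J₂,J₃,p′) and z ∈ D₁×D₂×D₃ ⊂ ℂ³. The pair (H₁,τ) is a diffeomorphic function of I. Thus

C ≅ 𝕋^{n−3}×Q_C, where Q_C = 𝒫_C×D₁×D₂×D₃.

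Call C and C′ *adjacent* if 𝒫_C meets 𝒫_{C′} and their spots agree in at least two of the three factors.

The adjacency graph is connected. Indeed, every τ ∈ 𝒫 lies in some 𝒫_C by Proposition 5(c). All cells over τ are connected by changing one spot at a time. Their component in the graph is a locally constant function of τ, hence constant.

Fix a walk C₀, C₁, … in this countable graph that visits every cell infinitely often.

### 4.2 Bridges and corridors

By (F1), embed Σ as a Lagrangian in the punctured open unit ball of ℂ². By Weinstein's theorem, it has a neighbourhood 𝒩 in that punctured ball with a symplectomorphism ι: 𝒩 → {r<2r₀} ⊂ T\*Σ. Put ρ = (r∘ι)/r₀.

Let f(s) = exp(−1/(1−s²)) for |s| < 1, and f(s) = 0 otherwise.

We use two kinds of smooth nonnegative functions, called **pieces**. Each is extended by zero outside its coordinate domain. The constant κ > 0 below depends on the piece and is small enough that its support is compact in that domain.

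A **bridge of type 3** is specified by spots B₁, B₂, a point c ∈ D₁×D₂, a small a > 0, and a closed ball W ⊂ 𝒫 on which E₁ ∈ h(B₁) and E₂ ∈ h(B₂). Let W have centre τ\* and radius ℓ, and put (ζ₁,ζ₂) = ((z₁,z₂)−c)/a. The piece is

f(ρ(ζ₁,ζ₂)) · f(|τ−τ\*|/ℓ) · f((H₁−1/2)/κ). (2)

We also require κ < min_W E₃. The function (2) depends on x₃ only through h(x₃), so it extends across all the tori and spots of the third factor at these energies. Bridges of types 1 and 2 are defined by the same formula, using spots in the other two factors.

A **corridor** in a cell C is specified by a compact cylinder Δ = (interval)×(ball) ⊂ ℝ^{n−4} and smooth maps

τ: Δ → 𝒫_C, c: Δ → ℂ³, a: Δ → (0,∞), A: Δ → U(3).

We require τ to be a local diffeomorphism, and

(y,ζ) ↦ (τ(y), c(y)+a(y)A(y)ζ) (3)

to embed Δ×{|ζ|≤2} in Q_C. Let χ be positive in int Δ and flat on ∂Δ. The piece is

f(ρ(ζ₁,ζ₂)) · f(|ζ₃|) · χ(y) · f((H₁−1/2)/κ). (4)

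Every piece is flat wherever it vanishes. In any cell it is independent of θ, so its support defines a closed subset of Q_C.

Consider a bridge of type 3 and a cell C having its two spots. A **port** of the bridge in C is a point (τ₀,(c,0)) with τ₀ ∈ ∂W, such that the ball {τ₀}×{|z−(c,0)| ≤ 2a} lies in Q_C. The port is *free* if this ball meets the support of no other piece constructed so far. Its *data* are (c,0), a and A = Id. For the other types, A is the corresponding permutation matrix.

**Lemma 8.** *There are pieces G₀, G₁, G₂, …, alternately bridges and corridors, such that:*

1. *nonconsecutive pieces have disjoint supports;*
2. *two consecutive pieces are both positive at some point of S₁;*
3. *near the intersection of two consecutive supports, the corridor has constant data c, a, A, equal to those of a port of the bridge;*
4. *⋃_l {G_l>0}∩S₁ is dense in S₁.*

By (3), overlapping pieces define the same a and the same (ζ₁,ζ₂).

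*Proof.* We construct a bridge G_{2i} with ports in C_i and C_{i+1}, and a corridor G_{2i−1} in C_i joining G_{2i−2} to G_{2i}. The induction hypothesis includes that the last bridge has a free port in the next cell. Start with any small bridge having a port in C₁.

Suppose G₀, …, G_{2i−2} are given, with a free port in C = C_i over τ₀.

*Step 1: the next bridge.* Say C_i and C_{i+1} share B₁ and B₂; the other cases are the same. Choose a closed ball W ⊂ 𝒫_{C_i}∩𝒫_{C_{i+1}} not containing τ₀.

Each earlier piece confines at least one of x₁, x₂ to a compact subset of a spot, and distinct spots are disjoint. Choose c with both coordinates close to the boundaries of D₁ and D₂, and take a small. Then the whole set

{x₁∈B₁, x₂∈B₂, |(z₁,z₂)−c| ≤ 2a}

misses all earlier supports.

These choices define G_{2i}. Take distinct τ₁, τ₂ ∈ ∂W. For small a they give free ports in C_i and C_{i+1} respectively. The old port remains free because τ₀ ∉ W.

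*Step 2: the supports do not separate the cell.* Let Z ⊂ Q_C be the union of the supports constructed so far, including the new bridge. We claim that Q_C∖Z is connected.

Each piece has a radial vector field that generates the fibre dilations of T\*Σ. It fixes the other coordinates, namely (τ,z_j) for a bridge of type j and (y,ζ₃) for a corridor. By (3) in the statement, these fields agree near overlaps, so they define a field near Z. Cut it off outside Z. Its trajectories stay in compact radial segments, so it is complete.

On Z we have dρ/dt = ρ. Hence Z is invariant in backward time, and every point of Z with ρ > 0 eventually leaves Z for good.

Join two points of Q_C∖Z by a path avoiding Z∩{ρ=0}, which has codimension two. Flowing for a long time moves the entire path out of Z, and the trajectories of its ends stay outside Z. This proves the claim.

*Step 3: a core arc.* The two ports in C lie outside Z, since 0 ∉ 𝒩. Join them by a smooth arc (τ(t),c(t)), 0 ≤ t ≤ 1, in Q_C∖Z. Near each end, let c(t) be constant, and let τ(t) lie on the outward radial ray from the ball W of that bridge.

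Since dim 𝒫 ≥ 2, general position allows us to assume that the arc is embedded, that τ′(t) ≠ 0, and that τ(t) ∉ {τ₀,τ₁,τ₂} for 0 < t < 1.

At successive visits to C, we treat the members U of a countable base of Q_C. If U ⊂ Z, then some piece is already positive somewhere in U. Otherwise we make the arc pass through U∖Z at an interior time.

*Step 4: thickening.* Extend the arc to [−δ,1+δ], keeping c constant and continuing τ radially into the two balls. Using a normal frame along τ(t), extend τ to a local diffeomorphism on

Δ = [−δ,1+δ]×{v ∈ ℝ^{n−5} : |v| ≤ δ′}.

Let c, a, A depend only on t. For t ≤ δ and for t ≥ 1−δ, use the data of the two ports. Interpolate A in the connected group U(3). Let a decrease to a small value a\* on [δ,2δ], equal a\* in the middle, and increase on [1−2δ,1−δ].

First choose δ small. The cross-sections for t ≤ 2δ and for t ≥ 1−2δ are then close to the free balls, so each meets no support except that of its own bridge. Also, the values τ(t) on these end segments are taken at no other time.

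Then choose δ′ and a\* small. The end parts of (3) are separated from the rest by their τ-coordinate, and the middle part is a thin neighbourhood of an embedded arc outside Z. So (3) is an embedding.

The corridor meets its two bridges only where t < δ or t > 1−δ, since on the tapering parts τ lies outside their balls. It overlaps both. It misses the port over τ₂, which therefore stays free. If the arc passes through U, then a whole cross-section lies in U, so the new piece is positive somewhere in U.

Taking κ small, these conclusions about supports hold in the full phase space. This completes the induction. Property (4) of the lemma follows from Step 3 and the density of the cells. ∎

### 4.3 Proof of Proposition 7

Near supp G_l, choose a vector field Y_l with Y_lH₁ = 1 that preserves τ and the ζ-coordinates of the piece. For a bridge of type 3, take a multiple of p·∂_p in the third factor. In all other cases, take a multiple of ∂/∂J₃. Its flow identifies

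{G_l>0} ≅ ({G_l>0}∩S₁)×(−κ_l,κ_l).

Put G = Σ ε_lG_l. Choose ε_l > 0 so small that the series converges in C^∞ to a function as small as desired, and

G < κ_l and |Y_lG| < 1 on supp G_l. (5)

This is possible because only consecutive supports meet.

The function ρ is well defined on {G>0}. Set

Ω = {G>0, ρ>0}, Π = a²·ι(ζ₁,ζ₂),

where multiplication by a² is fibre dilation in T\*Σ. This is well defined by Lemma 8(3), and r = a²r₀ρ.

**Verification of (T1).** Poisson brackets of functions independent of θ are computed in z with I fixed. In a corridor, y is locally a function of I, and for fixed I the map z ↦ (Π, aζ₃) is symplectic. So Π preserves brackets, and functions of Π commute with I and ζ₃. In a bridge, Π likewise preserves brackets, and functions of Π commute with H₁ and τ.

Near any point of {G>0}, all the pieces and H₂ are functions of mutually commuting quantities. These are r, H₁ and τ, together with |ζ₃|² at points in the support of a corridor. Hence ρ and all the G_l are first integrals, and Ω is invariant. Moreover dΠ(X_{H₂}) = λX_r with λ = −∂_rG. This is positive on Ω because f′ < 0 on (0,1).

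**Verification of (T2).** Take u = Gρ. It is constant along orbits and horizontal paths, by the same commutation relations. Since ρ < 1 on {G>0}, the set {u≥c} is a closed subset of the compact set {G≥c}.

**Verification of (T3).** First consider an orbit on which a corridor piece is positive. Use the coordinates (θ,H₁,y,m,ρ,ζ₃), where m = π ∈ M.

The quantities H₁, y, ρ and |ζ₃|² are constant. The point m follows the geodesic flow and ζ₃ rotates, at speeds that are smooth functions of these constants. The velocity of θ depends only on the other coordinates.

For a vector in E^c, the m-component is tangent to the geodesic flow. Its m- and ζ₃-components therefore grow at most linearly, and its θ-component at most quadratically.

On any other orbit in Ω, a bridge piece is positive and all other pieces vanish to infinite order. They do not affect the derivative of the flow. If the bridge has type j, the same description applies, with the rotation of ζ₃ replaced by the motion of x_j. This motion is the flow of h, at a speed that is a smooth function of first integrals. Proposition 5(b) gives subexponential growth.

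**Verification of (T4).** Fix m ∈ M. By (5), every Y_l-segment in {G_l>0} meets S₂ exactly once, transversally. Since Y_l preserves π, the set

F_l = S₂∩π⁻¹(m)∩{G_l>0}

is homeomorphic to the same set with S₁ in place of S₂.

For a corridor, this is 𝕋^{n−3} × int Δ × {0<ρ<1} × {|ζ₃|<1}. For a bridge of type j, it is a bundle over int W×{0<ρ<1} with fibre 𝕋^{n−4}×{h=E_j}. Both are connected, the second by Proposition 5(a).

The sets F_l and F_{l+1} meet. Indeed, by Lemma 8(2),(3), both pieces are positive at some point of S₁∩π⁻¹(m). Vary H₁ alone, in the coordinates of the corridor. Both pieces stay positive while |H₁−1/2| < min(κ_l,κ_{l+1}), and by (5) this segment meets S₂. Therefore S₂∩π⁻¹(m) = ⋃F_l is connected.

**Density.** Suppose a nonempty open subset O of S₂ misses Ω. Since {ρ=0} has codimension two in {G>0}, we have G = 0 on O. So O is an open subset of S₁ on which G vanishes. This contradicts Lemma 8(4). ∎

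## 5. Proof of the Theorem

Proposition 5 makes H₁−H₀ arbitrarily small in C^k. Proposition 7 gives H₂, arbitrarily close to H₁, with a tube that is dense in its energy surface. Proposition 1 gives a Hamiltonian H₃, arbitrarily close to H₂, with a forward orbit dense in H₃⁻¹(1/2).

Finally, multiply H₃−H₀ by a fixed compactly supported cutoff equal to one on {|p|≤3}, and add H₀. When the perturbations are small, this changes neither the level 1/2 nor the flow on it, and gives the required H. ∎
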